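\documentclass[12pt]{article}
\usepackage[left=1in,right=1in,top=1in,bottom=1.5in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\cl}{\operatorname{cl}}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{Borsuk's problem on spheres of every radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A family of vectors is intersecting if it avoids the minimum scalar product of the ambient family. We find how many intersecting families may be needed to cover a family of unit vectors, for every value of that minimum, up to a polylogarithmic factor in the exponent. In geometric terms, for $0<\delta\le1$ some set of diameter $1$ on a sphere of radius $\frac12+\delta$ in $\R^n$ needs $\exp(\delta n/\log^Cn)$ parts of smaller diameter, while $O(n^{5/2}e^{2\delta n})$ parts always suffice. Thus Borsuk's conjecture on spheres breaks down at $\delta=n^{-1+o(1)}$. Behind this lies a general rounding theorem: after a small perturbation in slightly higher dimension, the approximate Borsuk number of any bounded set becomes the exact Borsuk number of a finite set. The proof combines the Frankl--R\"odl theorem with expander codes and probabilistically checkable proofs.
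\end{abstract}

\section{Introduction}

Two $k$-subsets of $[n]=\{1,\ldots,n\}$, $n\ge 2k$, are disjoint exactly when their characteristic vectors have the least possible scalar product. Frankl and Kupavskii \cite{FK} therefore called a subfamily of a family of vectors \textit{intersecting} if it avoids the minimum scalar product. They found the largest intersecting families of $\{0,\pm1\}$-vectors with $k$ coordinates $+1$ and one coordinate $-1$.

The motivation for such questions is geometric. For vectors of equal length, the intersecting subfamilies are the subsets of smaller diameter. Borsuk \cite{Bor} asked whether every bounded set in $\R^n$ splits into $n+1$ such subsets. Kahn and Kalai \cite{KK} deduced from the Frankl--Wilson theorem \cite{FW} that $c^{\sqrt n}$ parts may be needed, where $c>1$. Raigorodskii \cite{Rai} improved $c$ by using $\{0,\pm1\}$-vectors, and $c=1.37$ was recently reached in \cite{AKKR}. A counterexample in dimension $9$ is given in \cite{OAI}.

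In this paper we study how the answer depends on the value of the minimum scalar product or, equivalently, on the radius of the sphere that carries a set of diameter $1$.

\begin{defn}
For a bounded set $X\subset\R^n$ of positive diameter, let $b(X)$ be the least number of parts of smaller diameter into which $X$ can be split. For $r\ge\frac12$ let $f_r(n)$ be the maximum of $b(X)$ over the sets $X$ of diameter $1$ on a sphere of radius $r$ in $\R^n$.
\end{defn}

The Borsuk--Ulam theorem gives $f_{1/2}(n)=n+1$, and the Kahn--Kalai sets have $r$ close to $1/\sqrt2$. The intermediate radii were studied by Kupavskii and Raigorodskii (see \cite{AKKR} for further bounds).

\begin{thm}[\cite{KR}]\label{thmkr}
If $k$ is a fixed positive integer and $r>\frac12\sqrt{\frac{2k+1}{2k}}$, then $f_r(n)\ge(c+o(1))^{n^{1/(2k)}}$ for some $c>1$. Also, $f_r(n)>n+1$ for large $n$ if $r>\frac12+C\frac{\log\log n}{\log n}$.
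\end{thm}

The exponent $1/(2k)$ tends to $0$ as $r\to\frac12$. Our first result gives the true dependence on the radius, up to a polylogarithmic factor. Here $\delta$ may depend on $n$ in any way.

\begin{thm}\label{thmsphere}
There is a constant $C$ such that for all large $n$ and all $0<\delta\le1$
\begin{equation}\label{eqmain}
\exp\Bigl(\frac{\delta n}{\log^Cn}\Bigr)\le f_{\frac12+\delta}(n)\le Cn^{5/2}\exp(2\delta n).
\end{equation}
\end{thm}

The upper bound is classical, and the content of the theorem is the lower bound. It locates the radius at which Borsuk's conjecture stops being true.

\begin{cor}\label{corthr}
For large $n$ we have $f_{\frac12+\delta}(n)\le n+1$ if $\delta\le\frac1{4n+12}$, and $f_{\frac12+\delta}(n)>n+1$ if $\frac{\log^{C+2}n}{n}\le\delta\le1$.
\end{cor}

Where do such sets come from? It is easy to force many parts if their diameters must drop by a definite amount.

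\begin{defn}
For a set $X$ of diameter $1$, let $b_\varepsilon(X)$ be the least number of parts of diameter at most $1-\varepsilon$ into which $X$ can be split.
\end{defn}

A sphere in $\R^n$ has $b_\varepsilon\ge e^{\varepsilon n}$ but $b=n+1$. Our second result says that a small perturbation closes this gap, for every set.

\begin{thm}\label{thmround}
There is a constant $C$ with the following property. Let $X\subset\R^n$ have diameter $1$, let $0<\varepsilon<\frac13$, and put $\lambda=\log(n/\varepsilon)$. Then there is a finite set $Y\subset\R^N\supset\R^n$, where $N\le n\lambda^C$, which lies within Hausdorff distance $\sqrt\varepsilon\,\lambda^C$ of $X$ and satisfies
$$b_\varepsilon(X)\le b(Y)\le b_{3\varepsilon}(X).$$
\end{thm}

Both theorems are derived from the next one. It states that any efficiently computable function is a minimum of scalar products of short vectors in low dimension, and that even exponentially sparse subfamilies cannot avoid this minimum.

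\begin{thm}\label{thmmin}
There is a constant $C$ with the following property. Let $g:\{0,1\}^\ell\times\{0,1\}^\ell\to\{0,1,\ldots,R\}$ be a symmetric function computed by a Boolean circuit of size at most $s$, and put $\lambda=\log(2sR)$. Then there are a finite set $\Omega$ and vectors $\varphi(x,\alpha)\in\R^N$, for $x\in\{0,1\}^\ell$ and $\alpha\in\Omega$, with $N\le s\lambda^C$ and common squared length $P\le R\lambda^C$, such that:
\begin{itemize}
\item[(a)] $\langle\varphi(x,\alpha),\varphi(y,\beta)\rangle\ge g(x,y)$ for all $x,y,\alpha,\beta$;
\item[(b)] if $x\ne y$ and $\mathcal F\subset\Omega$ has size at least $2^{-s}|\Omega|$, then equality holds in (a) for some $\alpha,\beta\in\mathcal F$.
\end{itemize}
\end{thm}

Kalai \cite{Kal} asked whether $f_r(n)$ is exponential in $n$ for every fixed $r>\frac12$. Theorem~\ref{thmsphere} confirms this only up to the factor $\log^Cn$ in the exponent, which we do not remove.

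Section~\ref{secsum} outlines the argument. Section~\ref{secpart} collects simple facts on partitions of spheres, and Section~\ref{secaux} develops the tools. Theorems~\ref{thmsphere} and~\ref{thmround} are deduced from Theorem~\ref{thmmin} in Section~\ref{secded}, and Theorem~\ref{thmmin} is proved in Section~\ref{secmin}.

All logarithms are binary. Circuits have fan-in two, and their inputs count towards their size.

\section{Summary}\label{secsum}

We describe the proof of Theorem~\ref{thmmin} informally.\\

The constructions in \cite{KK} and \cite{KR} apply a polynomial with non-negative coefficients to one long scalar product, which raises the dimension to a power. We cut $\alpha$ and $\beta$ into many \textit{cells} of polylogarithmic length instead. The scalar product within a cell is read as a letter, so that a pair $\alpha,\beta$ spells a word. We add up polynomials that involve boundedly many cells each, and the dimension stays nearly linear. On letters these polynomials can take any values we like. We use them to check a proof, written in the word, of the value of $g(x,y)$.\\

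A family $\mathcal F$ can \textit{break} some cells, for example by being constant on them. A broken cell adds a positive excess to the scalar product, and for (b) this excess must be refunded exactly. So the word also lists the broken cells and claims a refund. For (a), a false claim must be punished. It cannot be checked at the cell in question, whose surroundings may be broken too. It is checked elsewhere, against an error-correcting encoding of the difference of $\alpha$ and $\beta$.\\

This looks circular in two ways. First, to write the claim we must fix some bits of the encoding, which shrinks $\mathcal F$ and might break more cells. Lemma~\ref{lemgame} lets us catch such cells in time and set them to a harmless blank letter, and Lemma~\ref{lemblank} gives proofs that tolerate blanks. Second, the proof has to speak about the cells in which it is written. We arrange this by fixing the format of the construction before the proof system is chosen.\\

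Lemma~\ref{lemgame} adapts the thickness argument of Raz and McKenzie \cite{RM}; see also \cite{GPW}, and \cite{CKLM}, where it is applied to Hamming distances. A related simulation technique was used to pass the exponent $\sqrt n$ for extension complexity in \cite{GJW}. The codes are those of Tanner \cite{Tan} and Sipser--Spielman \cite{SS}. The suggestion to attack Borsuk's problem with error-correcting codes is due to Kalai \cite{Kal}.

\section{Comparing the partitions}\label{secpart}

The following facts about partitions of a whole sphere are standard.

\begin{prop}\label{proppart}
Let $r=\frac12+\delta$.
\begin{itemize}
\item[(i)] If $\delta\le1$, then $f_r(n)=O(n^{5/2}e^{2\delta n})$.
\item[(ii)] If $\delta\le1/(4n+12)$, then $f_r(n)\le n+1$.
\item[(iii)] For $0<\varepsilon\le\frac12$, every partition of the unit sphere in $\R^n$ into sets of diameter at most $2(1-\varepsilon)$ has at least $e^{\varepsilon n}$ parts.
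\end{itemize}
\end{prop}

\begin{proof}
(i) By a theorem of Rogers \cite{Rog}, a ball of radius $\rho>1$ can be covered by $O(n^{5/2}\rho^n)$ unit balls. Take $\rho=2r(1+1/n)$ and rescale.

(ii) Identify $\R^n$ with the zero-sum hyperplane in $\R^{n+1}$, and split its unit sphere according to the position of the smallest coordinate. Let $x,y$ lie in one part and have smallest coordinates $-a,-b$. Then $0\le\sum_i(x_i+a)(y_i+b)=\langle x,y\rangle+(n+1)ab$ and $|x+y|^2\ge4ab$. Since $|x+y|^2=2+2\langle x,y\rangle$, we get $|x+y|^2\ge4/(n+3)$. On the sphere of radius $r$ the parts thus have squared diameter at most $(1+2\delta)^2(1-\frac1{n+3})<1$.

(iii) The convex hull of a part and the origin has diameter at most $2(1-\varepsilon)$. By the isodiametric inequality it fills at most a $(1-\varepsilon)^n$ fraction of the unit ball. These hulls cover the ball.
\end{proof}

\section{Auxiliaries from extremal set theory and coding theory}\label{secaux}

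\subsection{Cells}\label{seccells}

For $b$ divisible by $4$ let $\Omega_b$ be the set of vectors in $\{\pm1\}^b$ with zero sum. Scalar products in $\Omega_b$ are divisible by $4$. Fix an alphabet $\Sigma=\{-1,\ldots,-q\}$, and call $\bot=-1$ the \textit{blank} letter.

Let $V$ be a finite set of \textit{cells}, let $p\ge4$ be a power of two, and put $\Omega=(\Omega_p\times\Omega_{p^2})^V$. So each cell has two \textit{blocks}, a short one and a long one. Given $\alpha,\beta\in\Omega$ and a cell $c$, let $4t_c$ and $4u_c$ be the scalar products of $\alpha$ and $\beta$ in the short and the long block of $c$, respectively.

\begin{defn}
The cell $c$ is \textit{intact} if $t_c=-1$ and $u_c\in\Sigma$, and \textit{broken} otherwise. The pair $\alpha,\beta$ \textit{shows} the assignment $a:V\to\Sigma$ given by $a_c=u_c$ for intact cells and $a_c=\bot$ for broken cells.
\end{defn}

\begin{lem}\label{lempoly}
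For each $F:\Sigma^j\times\{\pm1\}\to\Z$ there is a polynomial $\tilde F(t_1,u_1,\ldots,t_j,u_j,z)$ with non-negative coefficients that has the following property. For all integers $t_i,u_i$ and $z=\pm1$, the \emph{excess} $\tilde F-F(a_1,\ldots,a_j,z)$ is a non-negative integer, and it is zero if all $j$ cells are intact.
\end{lem}

\begin{proof}
Let $F_0(u_1,\ldots,u_j,z)$ interpolate $F$, with degree less than $q$ in each $u_i$ and at most $1$ in $z$. As $\Sigma$ consists of consecutive integers, $F_0$ takes integer values on $\Z^j\times\{\pm1\}$. Put
$$\omega=\prod_{i=1}^j\Bigl(1+(t_i+1)^2+\prod_{a=1}^q(u_i+a)^2\Bigr),\qquad \tilde F=F_0+H(2+z)(\omega-1),$$
where $H$ is a large integer. The polynomial $(2+z)(\omega-1)$ has non-negative coefficients and contains every monomial of $F_0$. So $\tilde F$ has non-negative coefficients. If all cells are intact, then $\omega=1$. Otherwise $\omega\ge2$, and since $|F_0|=O(\omega)$, we get $\tilde F\ge(H/2-O(1))\omega\ge\max F$.
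\end{proof}

\subsection{Prescribing scalar products in a dense family}

We write $\mu$ for the uniform probability measure on the set at hand. We use the two-family forbidden intersection theorem (see also \cite[Theorem 7]{KL}) for $b/2$-subsets of $[b]$ and intersection size $b/4+a$.

\begin{thm}[\cite{FR}]\label{thmfr}
There is $\gamma>0$ such that the following holds for $b\ge b_0(q)$ and $a\in\Sigma$. If $X,Y\subset\Omega_b$ and $\mu(X),\mu(Y)\ge2^{-3\gamma b}$, then $\langle x,y\rangle=4a$ for some $x\in X$, $y\in Y$.
\end{thm}

In the next lemma a \textit{question} is a function $f:\Omega\to\F_2$, and an \textit{answer} is an element of $\F_2$. Questions come one at a time and may depend on everything announced earlier.

\begin{lem}\label{lemgame}
Let $p\ge\max\{p_0(q),\log^2|V|\}$, and let $\mathcal F\subset\Omega$ satisfy $\mu(\mathcal F)\ge2^{-s}$. One can announce a set $D\subset V$ with $|D|\le s$, and then answer questions while announcing sets $D\subset Z_0\subset Z_1\subset\ldots\subset V$, so that after $i$ answers the following hold.
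\begin{itemize}
\item[(a)] $|Z_i|\le3s+4+4i$.
\item[(b)] Every assignment that is blank on $Z_i$ is shown by a pair $\alpha,\beta\in\mathcal F$ that has no broken cell outside $D$, and for which $f(\alpha)+f(\beta)$ is the given answer for each question $f$ asked so far.
\end{itemize}
\end{lem}

\begin{proof}
For a block $j$ of length $b_j$ put $\xi_j=2^{-\gamma b_j}$. Then $\sum_j\xi_j\le1/8$. We maintain non-empty families $\A,\B\subset\mathcal F$ and a set $I$ of \textit{free} blocks. All three only shrink.

Let $\A_I$ be the projection of $\A$ to the free blocks. For $j\in I$, a \textit{$j$-line} is a maximal non-empty set of elements of $\A_I$ that agree outside $j$. We view it as a subset of $\Omega_{b_j}$. Call $\A$ \textit{thick} if, for each $j\in I$, every $j$-line has measure at least $\xi_j^2$. Call $j$ \textit{thin} for $\A$ if $\mu(\A_{I-j})>\mu(\A_I)/\xi_j$.

If we impose a condition on the block $j$ and then remove $j$ from $I$, a thick family stays thick. Indeed, each line in another direction is kept or discarded as a whole. We use two further operations.\\

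\textit{Pruning.} Suppose that no block is thin for $\A$, and that $\A'\subset\A$ has $|\A'_I|\ge|\A_I|/2$. Delete from $\A'$, one by one, the preimages of lines that violate thickness. In direction $j$ this removes at most $|\A_{I-j}|\,\xi_j^2|\Omega_{b_j}|\le\xi_j|\A_I|$ elements of the projection. So we obtain a thick $\A''\subset\A'$ with $|\A''_I|\ge|\A_I|/4$.

\textit{Freezing.} Suppose that $\A,\B$ are thick and $j$ is thin for one of them, say $\A$. Let $y$ be the $j$-th block of a random element of $\B_I$. For a given $j$-line of $\A_I$, the vectors having scalar product $-4$ with none of its elements form a set of measure less than $\xi_j^3$, by Theorem~\ref{thmfr}. As $\B$ is thick, $y$ falls in this set with probability at most $\xi_j$. Hence, with probability at least $3/4$, half or more of the $j$-lines contain an $x$ with $\langle x,y\rangle=-4$. With probability at least $1/2$, the value $y$ is taken by at least $|\B_I|/(2|\Omega_{b_j}|)$ elements of $\B_I$.

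Fix a $y$ with both properties. Keep the $\alpha\in\A$ with $\langle\alpha_j,y\rangle=-4$ and the $\beta\in\B$ with $\beta_j=y$, and remove $j$ from $I$. Both families stay thick, and $\mu(\A_I)\mu(\B_I)$ is multiplied by at least $1/(4\xi_j)\ge2$.\\

We start with $\A=\mathcal F$ and all blocks free, and repeat the following while there is a thin block. If it is short, remove it from $I$. If it is long, remove both blocks of its cell from $I$, and make $\A$ constant on the short one, choosing the value that leaves the largest projection. Each step at least doubles $\mu(\A_I)$, because $2^{\gamma p^2-p}\ge2$. So there are at most $s$ steps. Let $D$ be the set of cells involved. Now prune $\A$, put $\B=\A$, and freeze blocks until none is thin.

Given a question $f$, restrict each of $\A,\B$ to a subfamily on which $f$ is constant, keeping at least half of the projection. Answer with the sum of the two constants. Then prune both families and freeze blocks until none is thin. Let $Z_i$ be the set of cells with a non-free block after $i$ answers.

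After the first pruning $\mu(\A_I)\mu(\B_I)\ge2^{-2s-4}$. A question divides this product by at most $16$, and a freezing at least doubles it. So there are at most $2s+4+4i$ freezings, which gives (a).

For (b), let $a$ be blank on $Z_i$. Treat the free blocks one at a time. For the block $j$, apply Theorem~\ref{thmfr} to a $j$-line of $\A_I$ and a $j$-line of $\B_I$, fix $\alpha_j,\beta_j$ accordingly, and remove $j$ from $I$. In this way we get $t_c=-1$ in the free short blocks and $u_c=a_c$ in the free long blocks. Frozen blocks give the value $-1$, as required. So the cells outside $D$ are intact and show $a$. A cell of $D$ has either $u_c=-1$ or $t_c=p/4$, and shows $\bot$ in both cases.
\end{proof}

\subsection{Labelings of expanders}

Let $\theta\le1/8$ be a small positive constant, to be chosen in the proof of Lemma~\ref{lemblank}. Fix a power of two $d\ge144/\theta^2$. An \textit{expander} is a simple $d$-regular graph whose eigenvalues, except the largest, have absolute value at most $\theta d/4$. Expanders on $\nu$ vertices exist for all large $\nu$ \cite{Fri}. They satisfy the standard inequalities
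\begin{equation}\label{eqmix}
e(A,B)\le\frac d\nu|A||B|+\frac{\theta d}4\sqrt{|A||B|},\qquad e(B,\bar B)\ge\frac d{2\nu}|B||\bar B|.
\end{equation}
The first one immediately gives the following.

\begin{prop}\label{propexp}
Let $\eta\ge\theta$ and $|B|\le\eta\nu/2$. If every vertex of $A$ has at least $\eta d$ neighbours in $B$, then $|A|\le|B|/4$.
\end{prop}

Let $\F$ be the field with $2^{2d}$ elements. If the edges are labeled by elements of $\F$, the \textit{view} of a vertex is the vector of labels on its $d$ edges.

\begin{lem}\label{lemcode}
In an expander one can choose, for each vertex $v$, a subspace $C_v\subset\F^d$ of \emph{legal} views and a linear map $\pi_v:C_v\to\F$, so that:
\begin{itemize}
\item[(a)] two distinct legal views of $v$ differ on at least $d/2$ edges;
\item[(b)] for any \emph{data} $(a_v)_v$, $a_v\in\F$, exactly one labeling has all its views $x_v$ legal and satisfies $\pi_v(x_v)=a_v$ for all $v$.
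\end{itemize}
\end{lem}

\begin{proof}
Give each $v$ a $\frac d2\times d$ matrix $H_v$ of indeterminates. Its last row will define $\pi_v$, and $C_v$ will be the kernel of the other rows. Property (a) holds if all maximal minors of these other rows are non-zero. Property (b) holds if the square linear system $x\mapsto(H_vx_v)_v$ has non-zero determinant. This determinant is not the zero polynomial: take an Eulerian orientation and let $H_v$ select the edges leaving $v$. The product of the determinant and all the minors has degree at most $2^d+1<|\F|$ in each indeterminate. So it is non-zero at some point over $\F$.
\end{proof}

The labeling in (b) depends linearly on the data. To store more data we use several \textit{layers}, that is, several labelings in parallel. Both properties remain true.

\subsection{Constraint systems that tolerate blanks}

A \textit{constraint} is a relation imposed on two variables. We need the assignment testers of quasi-linear size constructed by Dinur, building on \cite{BS}.

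\begin{thm}[{\cite[Section 9]{Din}}]\label{thmpcp}
There are a finite alphabet and a constant $\eta_0>0$ with the following property. For each circuit of size $S$ there is a list of $S\log^{O(1)}S$ constraints, on its Boolean inputs and on auxiliary variables over this alphabet, such that:
\begin{itemize}
\item every accepted input extends to an assignment satisfying all constraints;
\item if an input is at relative Hamming distance at least $\rho$ from all accepted inputs, then each of its extensions violates at least an $\eta_0\rho$ fraction of the constraints.
\end{itemize}
\end{thm}

In the next lemma some non-blank letters of $\Sigma$ are designated as \textit{on}. The \textit{output} of an assignment to a set of variables containing $[\nu]$ is the string in $\{0,1\}^\nu$ that records which of the variables $1,\ldots,\nu$ are on.

\begin{lem}\label{lemblank}
There are such an alphabet $\Sigma$ and an integer $C_0$ with the following property. Let $\nu$ be large, and let $\mathcal L\subset\{0,1\}^\nu$ contain the zero string and be accepted by a nondeterministic circuit of size $S\ge\nu$. Then there is a system of at most $S\log^{C_0}S$ constraints over $\Sigma$, each satisfied by $(\bot,\bot)$ and with each variable in at most $\frac S\nu\log^{C_0}S$ of them, such that:
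\begin{itemize}
\item[(a)] if an assignment violates $\zeta$ constraints, then its output differs from some string of $\mathcal L$ in at most $C_0\zeta$ places;
\item[(b)] each set $Z$ of at most $\nu/C_0$ variables has a closure $\cl(Z)\subset[\nu]$, monotone in $Z$ and of size at most $2|Z|$, such that every $o\in\mathcal L$ vanishing on $\cl(Z)$ is the output of a satisfying assignment that is blank on $Z$.
\end{itemize}
\end{lem}

\begin{proof}
\textit{The main variables.} Take an expander on $[\nu]$ and apply Lemma~\ref{lemcode}. Fix a map from $\F$ onto the set of pairs $(o,J)$, where $o\in\{0,1\}$, $J\subset[d]$ and $|J|\le\theta d$. Through $\pi_v$, a legal view of $v$ determines such a pair. Replace the entries of the view in the positions $J$ by a new symbol $*$. The resulting word, marked as on if $o=1$, is an admissible letter for the variable $v$. The blank letter is also admissible and stands for the word $(*,\ldots,*)$. Distinct admissible words differ in at least $d/2-2\theta d\ge d/4$ places. For each edge we impose the \textit{edge constraint} that its two ends give it the same symbol.\\

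\textit{The copies.} Encode the letters of the main variables by binary strings of length $\kappa=O(S/\nu)$ at pairwise distance at least $\kappa/2$, where $\kappa\nu\ge S$. Consider a circuit of size $O(S)$ that takes $\kappa\nu$ code bits and a witness of at most $S$ bits. It accepts if the code bits encode a main assignment that satisfies all edge constraints, and the witness proves that the output lies in $\mathcal L$. Apply Theorem~\ref{thmpcp}. By repeating the list and adding trivial constraints we make its length $t\kappa\nu$ for an integer $t$, at the price of halving $\eta_0$.

The remaining variables of our system are copies of the variables of this list. Each listed constraint is imposed on two private copies. Each code bit has $t$ more copies, and each of these is \textit{tied} to the relevant main variable: it must equal the relevant bit of the encoding of that variable. The copies of one variable are joined by equality constraints, as in \cite{PY}. For this we use a graph of absolutely bounded degree in which any set of at most half of the vertices has at least as many outgoing edges as vertices.

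A copy may also be blank, and then all the above constraints containing it are satisfied. Distribute the $3t\kappa\nu$ copies equally among the main variables, called their \textit{parents}. Add the constraints that a copy is blank only if its parent is blank. Finally, an inadmissible value violates all constraints of its variable. The bounds on the size and the degrees are clear.\\

\textit{Proof of (a).} Replacing inadmissible values by $\bot$ creates no new violations and changes at most $2\zeta$ output bits. So we assume that there are none. We may also assume that $\zeta\le\theta\nu$. Let $B$ be the set of blank main variables.

If $|B|\ge4\theta\nu$, then $e(B,\bar B)\ge2\theta d|\bar B|$ by \eqref{eqmix}. A non-blank word has at most $\theta d$ stars, so $\zeta\ge\theta d|\bar B|\ge|\bar B|$. Thus the output is within distance $\zeta$ of the zero string.

Now let $|B|<4\theta\nu$. The implied constants in this paragraph do not depend on $\theta$ or $d$. There are $O(\theta t\kappa\nu)$ blank copies. Give them arbitrary admissible non-blank values. Then $O(\theta t\kappa\nu)$ listed, tie and equality constraints are violated. So only $O(\theta t\kappa\nu)$ copies disagree with the most popular value among the copies of the same variable. Hence the popular values violate an $O(\theta)$ fraction of the list, and their input part is within distance $O(\theta\kappa\nu)$ of an accepted input. Because of the ties, the popular code bits are also within distance $O(\theta\kappa\nu)$ of the encoding of our main assignment. Therefore our main assignment differs from an accepted one on a set $E$ of size $O(\theta\nu)$. We choose $\theta$ so that $|E|\le\nu/8$.

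A vertex of $E$ that lies on no violated edge has at least $d/4$ neighbours in $E$. By Proposition~\ref{propexp} there are at most $|E|/4$ such vertices. So $\frac34|E|\le2\zeta$, which proves (a).\\

\textit{Proof of (b).} Start from the set $Z'$ of the main variables in $Z$ and the parents of the copies in $Z$. Keep adding vertices that have more than $\theta d$ neighbours in the current set, and let $\cl(Z)$ be the result. It is monotone in $Z$. If $0<|Z|\le\theta\nu/4$, then the size never reaches $2|Z'|$, since at that moment the added vertices would contradict Proposition~\ref{propexp}.

For $v\notin\cl(Z)$ choose data representing the pair $(o_v,J_v)$, where $J_v$ is the set of edges from $v$ to $\cl(Z)$. Choose the other data arbitrarily, and take the labeling from Lemma~\ref{lemcode}. Give each $v\notin\cl(Z)$ its word, and make $\cl(Z)$ blank. All edge constraints hold and the output is $o$. Assign the copies using Theorem~\ref{thmpcp}, and then blank those whose parents are blank.
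\end{proof}

\section{Proof of Theorems \ref{thmsphere} and \ref{thmround}}\label{secded}

In this section we assume Theorem~\ref{thmmin}.

\begin{prop}\label{propround}
Let $T,R$ be positive integers, let $X\subset\Z^n\cap[-L,L]^n$ have squared diameter at most $T+R$, and put $\lambda=\log(4nLR)$. Let $G$ be the graph on $X$ joining $x,y$ when $|x-y|^2\ge T$, and assume that it has an edge. Then there are $P\le R\lambda^{O(1)}$ and a finite set $Y\subset X\times\R^N$, with $N\le n\lambda^{O(1)}$, such that $Y$ projects onto $X$, all second components have squared length $P/2$, and
$$(\operatorname{diam}Y)^2=T+P,\qquad b(Y)=\chi(G).$$
\end{prop}

\begin{proof}
Write the points as binary strings of length $\ell=O(n\lambda)$. The function $g(x,y)=\max\{|x-y|^2-T,0\}$, truncated at $R$, has a circuit of size at most $s$, where $3\ell\le s\le n\lambda^{O(1)}$. Apply Theorem~\ref{thmmin}, and let $Y$ consist of the points $(x,\varphi(x,\alpha)/\sqrt2)$ with $x\in X$, $\alpha\in\Omega$. The squared distance between two of them is
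\begin{equation}\label{eqdist}
|x-y|^2+P-\langle\varphi(x,\alpha),\varphi(y,\beta)\rangle\le\min\{|x-y|^2,T\}+P.
\end{equation}
By (b), the value $T+P$ is attained, and by \eqref{eqdist} it is attained only above edges of $G$. So $b(Y)\le\chi(G)$.

Now colour $Y$ with fewer than $\chi(G)$ colours. For each $\alpha$ there is an edge $xy$ of $G$ such that the points given by $(x,\alpha)$ and $(y,\alpha)$ have the same colour. There are at most $|X|^3\le2^s$ choices of an edge and a colour. So one choice serves all $\alpha$ in a family $\mathcal F$ of size at least $2^{-s}|\Omega|$. By (b), equality holds in \eqref{eqdist} for this edge and some $\alpha,\beta\in\mathcal F$. This is a monochromatic diameter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmround}]
Assume that $0\in X$ and put $L=\lceil8\sqrt n/\varepsilon\rceil$. Round the points of $LX$ to the nearest integer points. Distances change by at most $\varepsilon L/8$. Let $G$ join the rounded points at distance at least $(1-2\varepsilon)L$. Then $b_\varepsilon(X)\le\chi(G)\le b_{3\varepsilon}(X)$. Apply Proposition~\ref{propround} with $T=\lceil(1-2\varepsilon)^2L^2\rceil$ and $R=\lceil5\varepsilon L^2\rceil$, and divide the resulting set by $L$.
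\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsphere}]
The upper bound is Proposition~\ref{proppart}(i). For the lower bound we may assume that $\delta\ge1/n$, since $f_r(n)\ge2$. For a large constant $C'$ put
$$n'=\l\lfloor n/\log^{C'}n\rfloor,\qquad\varepsilon=\delta/\log^{C'}n,\qquad L=n^5.$$
For each unit vector $v\in\R^{n'}$, round the coordinates of $Lv$ towards zero. By the four-square theorem we can append four integers so that the length becomes exactly $L$. The resulting point is at distance $O(L^{1/2}n^{1/4})=o(\varepsilon L)$ from $Lv$. Let $X\subset\Z^{n'+4}$ be the set of these points, and let $G$ join those at distance at least $2(1-2\varepsilon)L$. By Proposition~\ref{proppart}(iii), $\chi(G)\ge e^{\varepsilon n'}$.

Apply Proposition~\ref{propround} with $T=\lceil4(1-2\varepsilon)^2L^2\rceil$ and $R=\lceil16\varepsilon L^2\rceil$. The set $Y$ has dimension $n'\log^{O(1)}n$ and lies on a sphere of squared radius $L^2+P/2$. After scaling $Y$ to diameter $1$, the radius becomes
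$$\sqrt{\frac{L^2+P/2}{T+P}}\le\frac12+\varepsilon\log^{O(1)}n.$$
The exponents $O(1)$ do not depend on $C'$. So for large $C'$ the dimension is at most $n-1$ and the radius is at most $\frac12+\delta$. Such a sphere is a hyperplane section of the sphere of radius $\frac12+\delta$ in $\R^n$. Hence $f_{\frac12+\delta}(n)\ge e^{\varepsilon n'}$.
\end{proof}

Corollary~\ref{corthr} follows from \eqref{eqmain} and Proposition~\ref{proppart}(ii).

\section{Proof of Theorem \ref{thmmin}}\label{secmin}

Increasing $s$ if necessary, we assume that $\lambda$ is larger than any constant we need. Choose powers of two $p,m,h$ with
$$\lambda^{C_1}\le p<2\lambda^{C_1},\qquad sp^{C_2}\le m<2sp^{C_2},\qquad 16R\le h<32R.$$
Here $C_1$ is a large constant, and $C_2$ is a large constant chosen last. No exponent written as $O(1)$ depends on $C_2$. Note that $\log m\le2\lambda$. Put $w=p^5$ and $k=2\log d+1$. We use the alphabet $\Sigma$ of Lemma~\ref{lemblank}, identified with $\{-1,\ldots,-q\}$ so that $\bot=-1$.

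\subsection{The format}

Fix an expander $G$ on $m$ vertices, with legal views as in Lemma~\ref{lemcode}. We use two labelings of $G$. The \textit{input labeling} has one layer. The \textit{memory labeling} has $p^4$ layers, so its views are binary strings of length $W=2d^2p^4\le w/2$.\\

\textit{The input.} Regard $x\in\{0,1\}^\ell$ as a polynomial over $\F_2$ of degree less than $\ell$. The input labeling of $x$ has as its data the at most $4\ell$ coefficients of $x$ and $x^3$, one per vertex, padded by zeros. The input labeling of a pair $x,y$ is the sum of those of $x$ and $y$. For $x\ne y$, the polynomials $x+y$ and $x^3+y^3=(x+y)((x+y)^2+xy)$ determine $xy$, and hence $\{x,y\}$. Together with Proposition~\ref{propexp} for $\eta=1/2$, this gives:
\begin{equation}\label{eqinput}
\begin{gathered}
\text{if $x'\ne y'$ and $\{x',y'\}\ne\{x,y\}$, then the input labelings}\\
\text{of these two pairs have different views at more than $m/4$ vertices.}
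\end{gathered}
\end{equation}

\textit{Stations.} Take a second expander on $m/w$ vertices, called \textit{stations}. Make each station the \textit{home} of $w$ vertices of $G$. An \textit{address} of a station consists of a walk of length $2\log w$ from it, together with a vertex whose home is the end of the walk. The address \textit{points to} this vertex. Each station has $w^k$ addresses.

For $Q\subset V(G)$ let $\Gamma(Q)$ be the set of stations with an address pointing into $Q$. The set $Q$ has at least $|Q|/w$ homes. Applying Proposition~\ref{propexp} with $\eta=1$ at each step of the walk, we get
\begin{equation}\label{eqgamma}
|\Gamma(Q)|\ge\min\{w^3|Q|,\ m/(2w)\}.
\end{equation}

\textit{Output cells.} There are $\nu$ output cells, $m\le\nu=O(\lambda m)$, of the following kinds.
\begin{itemize}
\item For each $0\le j\le\log h$ there are $m$ \textit{reward cells} of weight $2^j$.
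\item For each bit of each input view and each $\sigma\in\F_2$ there is an \textit{input cell}.
\item Each station has $k$ groups of $w$ \textit{address cells}. We identify its addresses with the ways to choose one cell from each group. It also has a \textit{value cell} $(i,\sigma)$ for each $i\in[W]$ and $\sigma\in\F_2$.
\end{itemize}

\textit{Registers.} For each relation on $\Sigma$ containing $(\bot,\bot)$ we reserve $pm$ \textit{slots}. Each slot has two \textit{registers}, and each output cell has one. A register holds $p+p^2$ bits. There are $O(pm)$ registers, and we store them in order as the data of the memory labeling, $O(p)$ at each vertex. Unused data bits are zero.\\

\textit{Terms.} Every register will later be attached to a cell, and we speak of its letter. A \textit{term} is one of the following integer functions of at most $k+1$ letters and at most one bit of a view. Its value is called its \textit{cost}, and is $0$ in all cases not listed.
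\begin{enumerate}
\item A slot costs $2C_0h$ if its two letters violate its relation.
\item A reward cell of weight $2^j$ costs $-2^j$ if it is on.
\item An input cell for $\sigma$ costs $h$ if it is on and its bit of the input labeling is not $\sigma$.
\item A station, an address pointing to $v$, and a value cell $(i,\sigma)$ together cost $h$ if these $k+1$ cells are on and the $i$-th bit of the memory view of $v$ is not $\sigma$.
\end{enumerate}
Write the bit as a sign $z=(-1)^{\text{bit}}$. Each term $\tau$ is a power of two, at most $h$, times a function from a fixed finite list. So Lemma~\ref{lempoly} gives it a polynomial $\tilde F_\tau$ of bounded degree with coefficients $O(h)$.

Suppose that the two parts of a register contain $\sigma_1$ and $\sigma_2$ ones, both numbers being even. To this register we assign the values $t=(p-2\sigma_1)/4$ and $u=(p^2-2\sigma_2)/4$. In this way the contents of the registers of $\tau$ and its bit determine an excess, which is an integer between $0$ and $hp^{O(1)}$.

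The \textit{vertices of} $\tau$ are those storing its registers and, for type 4, also the vertex $v$. Each vertex belongs to $p^{O(1)}$ terms. Fix $M=p^{O(1)}$ such that the terms of any one vertex always have total excess at most $hM$. Let $\rho$ be the least integer with $4^\rho\ge2M$. Then $d^\rho=p^{O(1)}$.

\subsection{Certificates}

A \textit{certificate} consists of the following.
\begin{itemize}
\item[(C1)] Two distinct strings $x',y'\in\{0,1\}^\ell$, and a set of at least $7m/8$ vertices of $G$.
\item[(C2)] A set $\T$ of terms and a set $U\subset V(G)$, each of size at most $m/w$, where $U$ contains all vertices within distance $\rho$ of the vertices of the terms in $\T$.
\item[(C3)] A legal \textit{claimed} memory view for each $v\in U$. These views agree on the edges inside $U$, and they give even $\sigma_1,\sigma_2$ in the registers of the terms in $\T$. Together with the input labeling of $x',y'$, they define a claimed excess $e'_\tau$ for each $\tau\in\T$.
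\item[(C4)] For some vertices of $U$, called \textit{displayed}, distinct stations and addresses pointing to them. Every other vertex of $U$ has all its neighbours in $U$.
\item[(C5)] A set of reward cells whose total weight is at most $hm/8$ and equals
$$m\bigl(R-g(x',y')\bigr)+\sum_{\tau\in\T}e'_\tau.$$
\end{itemize}
The output of the certificate is the string in $\{0,1\}^\nu$ in which exactly the following cells are on:
\begin{itemize}
\item the input cells spelling the input views of the pair $x',y'$ at the vertices in (C1);
\item for each displayed vertex, the $k$ cells of its address and the $W$ value cells of its station that spell its claimed view;
\item the reward cells in (C5).
\end{itemize}
Let $\mathcal L$ consist of these outputs and the zero string.

The set $\mathcal L$ is accepted by a nondeterministic circuit of size $m\lambda^{O(1)}$, with an exponent independent of $C_1$. Indeed, guess the certificate and the input labeling of $x',y'$. Computing $g(x',y')$ and the two cubes takes $m\lambda^{O(1)}$ gates, by fast multiplication \cite{Sch}. All other checks take $O(\lambda m)$ steps of a random access machine with $O(\lambda)$-bit words, since each vertex of $U$ and each term of $\T$ needs $O(w)$ steps. The machine keeps the two expanders and the matrices $H_v$ in a table of size $O(m)$. Such a computation is verified with overhead $\lambda^{O(1)}$ by guessing its transcript and checking the memory accesses with a sorting network (cf.\ \cite{GS}).

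\subsection{The vectors}

So far nothing depends on a choice of constraint system. Now apply Lemma~\ref{lemblank} to $\mathcal L$, with the output cells as $[\nu]$. For large $C_1$ we get at most $pm$ constraints, with each variable in at most $p$ of them. Put each constraint into a slot for its relation, and fill the unused slots with new dummy variables. Let $V$ be the set of all variables, regarded as cells. Every register is now attached to a cell, and each cell is involved in $p^{O(1)}$ terms. Define $\Omega$ as in Section~\ref{seccells}. Lemma~\ref{lemgame} applies, because $\log|V|=O(\lambda)$.

For $\alpha\in\Omega$, fill each register with the two blocks of its cell, writing $0$ for $+1$ and $1$ for $-1$. This defines the memory labeling of $\alpha$. The memory labeling of a pair $\alpha,\beta$ is the sum of those of $\alpha$ and $\beta$. By linearity, its registers mark the coordinates where $\alpha$ and $\beta$ differ. So the values $t,u$ of a register attached to $c$ are exactly $t_c,u_c$.

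Given $(x,\alpha)$ and $(y,\beta)$, we call the labelings of the pairs $x,y$ and $\alpha,\beta$ \textit{true}. Evaluating all polynomials at the true labelings, put
$$K=mR+\sum_\tau\tilde F_\tau.$$

Each $t_c$ and $u_c$ is the scalar product of a vector depending on $\alpha$ with the same function of $\beta$. Each sign $z$ is a product $\psi(x,\alpha)\psi(y,\beta)$ with $\psi=\pm1$. Products of scalar products are scalar products of tensor products, and all coefficients are non-negative. Hence
$$K=m\,\langle\varphi(x,\alpha),\varphi(y,\beta)\rangle$$
for some vectors $\varphi(x,\alpha)$. There are $mp^{O(1)}$ terms of bounded degree, so their dimension is $mp^{O(1)}\le s\lambda^C$. For $(x,\alpha)=(y,\beta)$ we have $t_c=p/4$, $u_c=p^2/4$ and $z=1$ throughout. So all vectors have the same squared length $P\le hp^{O(1)}\le R\lambda^C$.

Let $a$ be the assignment shown by $\alpha,\beta$, and let $e_\tau\ge0$ be the true excess of $\tau$. Then
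\begin{equation}\label{eqK}
K=mR+\sum_\tau e_\tau+\sum_\tau\operatorname{cost}_\tau(a).
\end{equation}
It remains to prove that $K\ge mg(x,y)$, with equality as required in (b).

\subsection{Proof of (a)}

Let $a$ violate $\zeta$ constraints of the system. By Lemma~\ref{lemblank}(a), its output differs from some $o\in\mathcal L$ in at most $C_0\zeta$ cells. The slots cost at least $2C_0h\zeta$. Let $\Pi$ be the total weight of the reward cells that are on in $o$. The reward terms cost at least $-\Pi-C_0h\zeta$.

Call a term of type 3 or 4 \textit{false} if it would cost $h$ when the output is $o$. If $\Phi$ false terms involve pairwise disjoint sets of cells, then at least $\Phi-C_0\zeta$ of them cost $h$ under $a$. So \eqref{eqK} gives
\begin{equation}\label{eqlow}
K\ge mR+\sum_\tau e_\tau+h\Phi-\Pi.
\end{equation}
If $o=0$, then $K\ge mR\ge mg(x,y)$. Otherwise fix a certificate with output $o$. We consider two cases.\\

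\textbf{(i)\ } Assume that $\{x',y'\}\ne\{x,y\}$. By \eqref{eqinput} and (C1), at least $m/8$ input terms are false. Since $\Pi\le hm/8$, inequality \eqref{eqlow} gives $K\ge mR$.\\

\textbf{(ii)\ } Assume that $\{x',y'\}=\{x,y\}$. Let $E\subset U$ be the set of vertices whose claimed view is not the true one. Let $E_i$ consist of the vertices of $E$ within distance $i$ of the vertices of the terms in $\T$. A term of $\T$ without a vertex in $E_0$ has $e'_\tau=e_\tau$. Therefore
\begin{equation}\label{eqpi}
\Pi\le m\bigl(R-g(x,y)\bigr)+\sum_\tau e_\tau+hM|E_0|.
\end{equation}

At a vertex $v\in E$, the claimed and true views differ on at least $d/2$ edges. If all neighbours of $v$ are in $U$, then the other ends of these edges are in $E$. We apply Proposition~\ref{propexp} with $\eta=1/2$, which is allowed because $|U|\le m/4$. By (C2) it gives $|E_{i+1}|\ge4|E_i|$ for $i<\rho$. By (C4) it shows that at most a quarter of $E$ is not displayed.

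Thus at least $\frac34\,4^\rho|E_0|\ge M|E_0|$ displayed vertices have a wrong view. Each of them gives a false term at its own station. So we may take $\Phi\ge M|E_0|$, and \eqref{eqlow} and \eqref{eqpi} give $K\ge mg(x,y)$.

\subsection{Proof of (b)}

Fix $x\ne y$ and $\mathcal F$ with $\mu(\mathcal F)\ge2^{-s}$, and take $D$ from Lemma~\ref{lemgame}. Let $\T$ be the set of terms involving a cell of $D$. Let $U_0$ be the set of vertices within distance $\rho$ of their vertices. There is $m_0=sp^{O(1)}$ with $s,|\T|,|U_0|\le m_0$. By the choice of $C_2$, we may assume that $m$ exceeds $m_0$ times any fixed power of $p$ that occurs below.\\

We build a set $Q\subset V(G)$ in rounds, starting from $Q=\emptyset$. Let $U$ be the union of $U_0$ and the set of neighbours of $Q$. In each round we ask, as questions in Lemma~\ref{lemgame}, for all bits of the memory views on $U$ that have not been asked yet. Let $Z$ be the current set $Z_i$, and let $\cl(Z)$ be the closure of its non-dummy part. Call a station \textit{blocked} if one of its cells is in $\cl(Z)$. A blocked station stays blocked.

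If the vertices of $U\setminus Q$ can be given distinct unblocked stations with addresses pointing to them, we stop. Otherwise, by Hall's theorem, there is a set $T\subset U\setminus Q$ such that $\Gamma(T)$ contains fewer than $|T|$ unblocked stations. We add $T$ to $Q$ and start a new round.

We claim that $|U|\le2m_0$ in every round. Suppose that this holds in the current one. Then at most $2m_0W\le m_0w$ questions have been asked. Hence $|Z|\le5m_0w$, and $|\cl(Z)|\le10m_0w$. The new set $Q$ is contained in $U$, and $\Gamma(Q)$ has at most $|Q|$ unblocked stations. So
$$|\Gamma(Q)|\le10m_0w+2m_0\le11m_0w<m/(2w).$$
By \eqref{eqgamma}, $|Q|\le11m_0/w^2$. In the next round $|U|\le m_0+d|Q|\le2m_0$, which proves the claim. Since $Q$ grows in each round, the process stops.\\

We now write down a certificate. Take $x'=x$ and $y'=y$, and in (C1) take the vertices with no input cell in $\cl(Z)$. There are enough of them, because $|\cl(Z)|\le m/8$. Take $\T$ and $U$ as above, and use the answers as the claimed views. They satisfy (C3), since by Lemma~\ref{lemgame}(b) they are the true views of some pair. Display $U\setminus Q$ at the unblocked stations found in the last round. Finally,
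$$m\bigl(R-g(x,y)\bigr)+\sum_{\tau\in\T}e'_\tau\le\frac{hm}{16}+m_0hp^{O(1)}\le\frac{hm}8.$$
The left-hand side is a non-negative integer. So it is the weight of at most $m/8$ reward cells of weight $h$ and at most one cell of each smaller weight. We choose these cells outside $\cl(Z)$.

The output $o\in\mathcal L$ of this certificate vanishes on $\cl(Z)$. By Lemma~\ref{lemblank}(b), it is the output of a satisfying assignment $a$ that is blank on $Z$ and on the dummy variables. Let $\alpha,\beta\in\mathcal F$ be the pair showing $a$ that Lemma~\ref{lemgame}(b) provides.

For this pair all claimed views are true. So $e_\tau=e'_\tau$ for $\tau\in\T$. The other terms involve only intact cells and have $e_\tau=0$. The slots cost nothing, because $a$ satisfies all constraints. The terms of types 3 and 4 cost nothing either: at each station at most one address is on, and every value that is on is true. By (C5) and \eqref{eqK},
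$$K=mR+\sum_{\tau\in\T}e_\tau-\Bigl(m\bigl(R-g(x,y)\bigr)+\sum_{\tau\in\T}e_\tau\Bigr)=mg(x,y).$$
This proves Theorem~\ref{thmmin}.\qed

\end{document}
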